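\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wid}{width}

\begin{document}

\title{Moment polytopes of monotone Hamiltonian spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
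We bound the moment polytope of a Hamiltonian torus action on a closed monotone symplectic manifold, with no assumption on the fixed point set. In dimension $2n\ge4$, the normalized polytope $\Delta$ satisfies $-\Delta\subset n^n\Delta$. We deduce that the moment polytopes of a family of such spaces of fixed dimension fit into a common box, up to lattice automorphisms, if and only if the orders of their finite stabilizers are bounded, and we give an explicit size for the box. This answers a question of Konstantis, Sabatini and Zoller. The proof averages over the branches of the spectral curve of equivariant quantum cohomology, which produces short chains of invariant spheres.
\end{abstract}

\maketitle

\section{Introduction}

A closed symplectic manifold $(M,\omega)$ is \emph{monotone} if $[\omega]=c_1(TM)$. These manifolds are the symplectic counterparts of Fano manifolds, which form a bounded family in each dimension \cite{Cam92,KMM92}. Monotone manifolds do not: from real dimension twelve on, their volume is unbounded \cite{FP10,KSZ26}. One would like to know which boundedness statements survive when a torus $T$ acts in a Hamiltonian way.

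The first invariant of such an action is its moment polytope. Monotonicity gives it a canonical normalization, as a lattice polytope $\Delta$ with the origin in its interior. For toric manifolds the origin is the only interior lattice point, so $\Delta$ is bounded by theorems of Hensley and Lagarias--Ziegler \cite{Hen83,LZ91}. For smaller tori there can be many interior lattice points, and this argument is not available. Konstantis, Sabatini and Zoller ask whether, in a fixed dimension and up to $\mathrm{GL}(r,\Z)$, where $r=\dim T$, the polytope still lies in a box of quantifiable size \cite[Question~(B)]{KSZ26}. As they observe, some hypothesis is needed, since passing to a subgroup can make the weights arbitrarily large.

We determine exactly which hypothesis is needed. Our first result needs none. Throughout, $M$ is connected of dimension $2n\ge 4$, and its fixed point set is arbitrary.

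\begin{thm}[Theorem~\ref{thm:asymmetry}]\label{thm:intro_asymmetry}
The normalized moment polytope of a Hamiltonian torus action on a closed monotone manifold satisfies
\[
-\Delta\subset C_n\Delta,\qquad C_n:=(n-1)+(n-1)^2+\dots+(n-1)^n<n^n.
\]
\end{thm}

\begin{thm}[Theorem~\ref{thm:box}]\label{thm:intro_box}
Suppose that the action is effective, and let $m$ be the largest order of a finite stabilizer. Let $D$ be the smallest side length of a coordinate cube containing $\Delta$, over all bases of the weight lattice. Then
\[
r^{-1/2}m^{1/r}\le D\le r\,n^{n+1}m.
\]
Hence the moment polytopes of a family of fixed dimension fit into a common box if and only if $m$ is bounded on the family.
\end{thm}

Both theorems come from a connectivity statement for a circle action with normalized Hamiltonian $H$. Fix an invariant compatible almost complex structure. Write $\dist(F,F')$ for the least total Chern number of a chain of invariant holomorphic spheres linking two fixed components (Definition~\ref{def:dist}).

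\begin{thm}[Theorem~\ref{thm:average}]\label{thm:intro_average}
Let $F_0$ be a fixed component of real codimension $2c$. There is a non-empty list of fixed components $F_1,\dots,F_k$, possibly with repetitions, such that
\[
\frac1k\sum_{i=1}^k H(F_i)=0\qquad\text{and}\qquad\frac1k\sum_{i=1}^k\dist(F_0,F_i)\le c.
\]
\end{thm}

The closest earlier result is in \cite{KSZ26}. It bounds $D$ in terms of $n$ and the Euler characteristic, for combinatorially maximal GKM$_3$ actions. In that setting the fixed points are isolated, and any three weights at a fixed point are linearly independent. Tall actions of complexity one are treated in \cite{CSS23}. For Fano manifolds, a bound as in Theorem~\ref{thm:intro_asymmetry} follows from the boundedness of the family.

Theorem~\ref{thm:intro_average} plays the role of rational chain connectedness in \cite{Cam92,KMM92}. Holmes \cite{Hol26} proved that a Hamiltonian GKM graph is connected by its edges of Chern number at most $n+1$. For our purpose it is essential to bound the total Chern number of a chain. The use of polynomiality of equivariant Gromov--Witten invariants to constrain fixed point data appears in \cite[\S5.3]{HM25} and \cite{Hol26}. The relation between low powers of the quantum parameter and chains of invariant curves is familiar from \cite{FW04}, and the Seidel element was applied to circle actions in \cite{MT06}. The spectral curve that we use is the Lagrangian of \cite{Tel14,GMP23}.

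Section~\ref{sec:spaces} contains the elementary estimates on weights and invariant spheres. Section~\ref{sec:QH} collects what we need from Gromov--Witten theory, and Section~\ref{sec:curve} proves Theorem~\ref{thm:intro_average}. The consequences are drawn in Section~\ref{sec:applications}:
\begin{itemize}
\item In Section~\ref{sec:asymmetry} we prove Theorem~\ref{thm:intro_asymmetry}, and bound all weights of a circle action by those at its minimum.
\item In Section~\ref{sec:box} we prove Theorem~\ref{thm:intro_box}. It suffices to control the stabilizers near one vertex.
\item In Section~\ref{sec:chern} we turn to isolated fixed points. For given $n$ and $m$, all Chern numbers are bounded linearly in the Euler characteristic. If the stabilizers are connected, there are finitely many complex cobordism classes in each dimension. We do not settle this finiteness for general actions, which is \cite[Question~(A)]{KSZ26}.
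\item In Section~\ref{sec:examples} we show that $C_2$ is optimal, and that the optimal constant grows at least exponentially with $n$.
\end{itemize}

\section{Monotone Hamiltonian spaces}\label{sec:spaces}

\subsection{The normalized moment map}

Let $T$ be a compact torus of rank $r\ge1$, with weight lattice $\Lambda\subset\mathfrak t^*$ and dual lattice $\Lambda^*\subset\mathfrak t$.

\begin{defn}
A \emph{monotone $T$-space} is a closed connected symplectic manifold $(M,\omega)$ of dimension $2n\ge4$, with $[\omega]=c_1(TM)$ in $H^2(M;\R)$, together with an effective Hamiltonian $T$-action. A \emph{fixed component} is a connected component of $M^T$.
\end{defn}

We list the weights $\alpha_1(F),\dots,\alpha_n(F)\in\Lambda$ at a fixed component $F$ with multiplicities, including the zero weights. Our signs are such that a moment map $\mu$ sends a neighbourhood of $F$ into the cone spanned by the weights, translated to $\mu(F)$. The equivariant symplectic class and the equivariant first Chern class have the same image in $H^2(M;\R)$, so they differ by a constant in $\mathfrak t^*$. Hence there is a unique moment map with
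\begin{equation}\label{eq:normal}
\mu(F)=-\sum_{j=1}^n\alpha_j(F)\qquad\text{for every fixed component }F,
\end{equation}
see \cite[\S3]{CSS23}. We always use this one, and put $\Delta:=\mu(M)$. By the convexity theorem \cite{Ati82,GS82}, $\Delta$ is the convex hull of the points $\mu(F)$, and a local minimum of a component of $\mu$ is a global minimum.

A non-zero $\xi\in\Lambda^*$ generates a non-trivial circle action with Hamiltonian $H=\langle\mu,\xi\rangle$. It need not be effective. It satisfies \eqref{eq:normal}, because each of its fixed components contains a $T$-fixed point. Until the end of Section~\ref{sec:curve} we fix such a circle action, and fixed components and weights refer to it. Put
\[
b:=-\min H,\qquad y:=1+H/b.
\]
The number $b$ is the sum of the weights at the minimum. Thus $b>0$, and $y\ge0$ on $M$.

\begin{lem}\label{lem:weights}
Every weight $w$ at a fixed component $F$ satisfies
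\[
-b\,y(F)\le w\le b\bigl(1+(n-2)y(F)\bigr).
\]
\end{lem}

\begin{proof}
For the first inequality we may assume $w<0$. Let $Y$ be the component containing $F$ of the fixed set of the cyclic subgroup of order $|w|$. It is a closed invariant symplectic submanifold, and $w$ is one of its weights at $F$. So the minimum of $H|_Y$ is attained at a fixed point $p$ with $H(p)<H(F)$. The representation of the cyclic group on $TM$ is constant along $Y$. By \eqref{eq:normal}, $H(p)\equiv H(F)$ modulo $|w|$. Therefore $|w|\le H(F)-H(p)\le b\,y(F)$.

The $n$ weights at $F$ add up to $-H(F)=b(1-y(F))$. Applying the first inequality to the $n-1$ weights other than $w$ gives the second.
\end{proof}

\begin{rem}\label{rem:weight_in_polytope}
The first inequality reads $H(F)+w\ge\min H$. Letting $\xi$ vary, we get $\mu(F)+\alpha_j(F)\in\Delta$ for every $T$-fixed component $F$ and every $j$.
\end{rem}

\subsection{Invariant spheres}

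Fix an invariant $\omega$-compatible almost complex structure $J$. An \emph{invariant sphere} is a simple $J$-holomorphic map $u\colon\CP^1\to M$ whose image is $S^1$-invariant. Its Chern number $c_1(u)$ is positive by monotonicity. Recall that two simple spheres either differ by a reparametrization or have at most countably many common points \cite[\S\S2.4--2.5]{MS12}. The following description is standard, cf.\ \cite{MT06}.

\begin{lem}\label{lem:sphere}
Let $u$ be an invariant sphere that is not contained in the fixed set. Its image contains exactly two fixed points $p_0,p_\infty$, which we call its \emph{poles}. They can be labelled so that
\[
0<y(p_\infty)-y(p_0)\le c_1(u)\bigl(1+(n-2)y(p_0)\bigr).
\]
\end{lem}

\begin{proof}
Since $u$ is simple, the circle action lifts to a non-trivial action on its domain by M\"obius transformations. In a suitable coordinate $\zeta$ we have $t\cdot u(\zeta)=u(t^a\zeta)$ for all $t\in S^1$, with an integer $a\ge1$. As $u$ is not constant on any circle, the fixed points in its image are $p_0=u(0)$ and $p_\infty=u(\infty)$. Localization on $\CP^1$ and \eqref{eq:normal} give
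\[
H(p_\infty)-H(p_0)=a\,c_1(u).
\]
In a chart at $p_0$ that linearizes the action, $u(\zeta)=\zeta^jv+O(|\zeta|^{j+1})$ with $j\ge1$ and $v\ne0$. By equivariance, $v$ has weight $ja$. Lemma~\ref{lem:weights} now gives $a\le b(1+(n-2)y(p_0))$.
\end{proof}

\begin{defn}\label{def:dist}
A \emph{chain} from $F$ to $F'$ consists of fixed components $F=G_0,G_1,\dots,G_l=F'$, with $l\ge0$, and invariant spheres $u_1,\dots,u_l$ such that $u_i$ has one pole in $G_{i-1}$ and the other in $G_i$. We let $\dist(F,F')$ be the minimum of $\sum_ic_1(u_i)$ over all chains, and $\infty$ if there is no chain.
\end{defn}

\begin{lem}\label{lem:stable}
If a genus zero $J$-holomorphic stable map of Chern number $d$ has an invariant image that meets $F$ and $F'$, then $\dist(F,F')\le d$.
\end{lem}

\begin{proof}
We may assume $F\neq F'$. The image is a connected union of finitely many distinct simple spheres, of total Chern number at most $d$. The circle permutes them, and it has no non-trivial finite quotient, so each of them is invariant. Two of them cannot share a non-constant orbit, so they meet only at fixed points. A chain from $F$ to $F'$ can therefore be selected from those that are not contained in the fixed set.
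\end{proof}

\begin{prop}\label{prop:growth}
Let $g(t):=1+(n-1)t$, and let $g^d$ be its $d$-th iterate. If $\dist(F,F')=d<\infty$, then $y(F')\le g^d(y(F))$.
\end{prop}

\begin{proof}
For $t\ge0$, the difference $g(t)-t=1+(n-2)t$ is positive and non-decreasing. Hence $t+e(1+(n-2)t)\le g^e(t)$ for every integer $e\ge1$. By Lemma~\ref{lem:sphere}, a chain satisfies $y(G_i)\le g^{c_1(u_i)}(y(G_{i-1}))$, whether the $i$-th step goes up or down. Since $g$ is increasing, these inequalities can be composed.
\end{proof}

\section{Quantum cohomology and shift operators}\label{sec:QH}

\subsection{Equivariant quantum cohomology}

We use only cohomology of even degree, with rational coefficients, and we measure degrees in complex units. Write $H^*_{S^1}(\mathrm{pt})=\Q[\lambda]$. The ring $H^{\mathrm{ev}}_{S^1}(M)$ is a free $\Q[\lambda]$-module of finite rank \cite{Kir84}.

Let $GW_d(x_1,x_2,x_3)\in\Q[\lambda]$ be the sum of the genus zero three-point equivariant Gromov--Witten invariants over all classes of Chern number $d$. For homogeneous classes it has the form $\nu\lambda^e$ with $\nu\in\Q$. We recall its description through the bundles
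\[
M_N:=S^{2N+1}\times_{S^1}M\longrightarrow\CP^N,
\]
which goes back to \cite{GK95}. Let $d>0$. After scaling the $x_i$, represent them by generic pseudocycles in $M_N$, and choose a generic compatible almost complex structure on the fibres. Consider the simple spheres of Chern number $d$ that lie in a fibre and have three marked points on these pseudocycles. Since $M$ is monotone, their moduli space defines a pseudocycle in $\CP^N$, as in \cite[Chapter~6]{MS12}. Its Poincar\'e dual is $\nu\lambda^e$.

\begin{defn}
The \emph{equivariant quantum cohomology} is the module $QH:=H^{\mathrm{ev}}_{S^1}(M)\otimes\Q[q]$, with the $\Q[\lambda,q]$-bilinear product determined by
\[
\int_M(x_1*x_2)\smile x_3=\sum_{d\ge0}GW_d(x_1,x_2,x_3)\,q^d.
\]
\end{defn}

This is a commutative associative graded algebra, with $\deg\lambda=\deg q=1$. Modulo $q$, its product is the cup product. We write $\kappa:=c_1^{S^1}(TM)$. By \eqref{eq:normal},
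\begin{equation}\label{eq:kappa}
\kappa|_p=-H(p)\lambda\qquad\text{for every fixed point }p.
\end{equation}

\subsection{A vanishing result}

The localization theorem gives a ring isomorphism
\begin{equation}\label{eq:loc}
H^{\mathrm{ev}}_{S^1}(M)[\lambda^{-1}]\cong\bigoplus_FH^{\mathrm{ev}}(F)[\lambda^{\pm1}].
\end{equation}
Let $\iota_F$ be the inclusion of $F$, with normal bundle $N_F$. Put
\[
[F]:=\iota_{F*}1,\qquad 1_F:=\iota_{F*}\bigl(e^{S^1}(N_F)^{-1}\bigr).
\]
The class $1_F$ is the unit of the summand of \eqref{eq:loc} indexed by $F$.

\begin{prop}\label{prop:vanishing}
The coefficient of $q^d$ in $[F]*1_{F'}$ vanishes for all $d<\dist(F,F')$.
\end{prop}

This also follows from the virtual localization theorem of \cite{Hir23}. We give a direct proof, which stays within the construction recalled above.

\begin{proof}
It suffices to show that $GW_d(x_1,x_2,x_3)=\nu\lambda^e$ vanishes when $x_1$ and $x_2$ are pushed forward from homogeneous classes in $H^{\mathrm{ev}}(F)$ and $H^{\mathrm{ev}}(F')$, and $x_3$ is any homogeneous class. The case $d=0$ holds because $F\cap F'=\emptyset$, so let $d>0$.

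Let $Z$ be the compact space of genus zero $J$-holomorphic stable maps of Chern number $d$ that meet $F$ and $F'$. By Lemma~\ref{lem:stable}, no $u\in Z$ has an invariant image. So for some $2$-form $\eta$, the function $t\mapsto\int(t\cdot u)^*\eta$ on $S^1$ is not constant. Taking a Fourier coefficient, we obtain a complex $2$-form of non-zero weight whose integral over $u$ is not zero. Integrals of $2$-forms are continuous under Gromov convergence. By compactness, there are forms $\eta_1,\dots,\eta_l$ with $t^*\eta_j=t^{k_j}\eta_j$ and $k_j\neq0$, such that
\[
\sigma(u):=\Bigl(\int u^*\eta_1,\dots,\int u^*\eta_l\Bigr)
\]
vanishes nowhere on $Z$. The map $\sigma$ is defined on all smooth maps from nodal spheres. It is equivariant, with values in the representation $V$ of weights $k_1,\dots,k_l$.

Take $N=e+l$. To a sphere in a fibre of $M_N$, the map $\sigma$ assigns a vector in the corresponding fibre of the vector bundle $V_N:=S^{2N+1}\times_{S^1}V$. Choose the generic almost complex structure close to $J$. Choose the representatives of $x_1$ and $x_2$ in small neighbourhoods of $F\times\CP^N$ and $F'\times\CP^N$. Let $P$ be the resulting pseudocycle in $\CP^N$, of real dimension $2l$. By Gromov compactness, $\sigma$ is bounded away from zero on $P$ and on all its limiting stable maps. It is also smooth on each stratum of limiting maps. Thus $\sigma$ lifts $P$ to a pseudocycle in $V_N$ whose closure misses the zero section. Its intersection number with the zero section is
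\[
\langle e(V_N),[P]\rangle=\pm\,\nu\,k_1\cdots k_l,
\]
so $\nu=0$.
\end{proof}

\subsection{Shift operators}

Let $z$ be a further variable of degree one. The \emph{quantum connection} is the operator
\[
\nabla:=zq\partial_q+\kappa*{}
\]
on $QH[z,q^{-1}]=H^{\mathrm{ev}}_{S^1}(M)\otimes\Q[z,q^{\pm1}]$. Shift operators are equivariant lifts of the Seidel representation \cite{Sei97}. We use the following known properties. See \cite{BMO11,Iri17} for projective varieties, \cite{LJ21,GMP23} for closed monotone manifolds, and \cite[\S3.4]{Cai26} for a general symplectic treatment.

\begin{thm}\label{thm:shift}
There is a $\Q[z,q^{\pm1}]$-linear automorphism $\mathbb S$ of $QH[z,q^{-1}]$, homogeneous of degree zero, such that:
\begin{enumerate}
\item $\mathbb S(\lambda x)=(\lambda+z)\,\mathbb S(x)$ for all $x$;
\item $\mathbb S\nabla=\nabla\mathbb S$;
\item modulo $z$, the operator $\mathbb S$ is quantum multiplication by an invertible element $s\in QH[q^{-1}]$, the \emph{equivariant Seidel element}.
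\end{enumerate}
\end{thm}

\begin{rem}
The operator $\mathbb S$ counts holomorphic sections of the $M$-bundle over $\CP^1$ clutched by the circle action or by its inverse, depending on conventions. We weight a section by $q$ raised to its \emph{vertical} Chern number. With this normalization, the dimension formula gives degree zero. The commutation relation has no correction term, because the vertical Chern class is the class that $\kappa$ induces on this bundle.
\end{rem}

Choose a homogeneous basis of $H^{\mathrm{ev}}_{S^1}(M)$ over $\Q[\lambda]$. Let $A(\lambda,q)$ be the matrix of $\kappa*{}$, and let $S=S_0+zS_1+\cdots$ be the matrix whose columns are the images of the basis under $\mathbb S$. Then $S_0$ is the matrix of $s*{}$. Properties (1) and (2) give
\[
zq\partial_qS+A(\lambda,q)S=S\,A(\lambda+z,q).
\]
The coefficient of $z$ in this equation is
\begin{equation}\label{eq:first_order}
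q\partial_qS_0+[A,S_1]=S_0\,\partial_\lambda A.
\end{equation}

\section{The spectral curve}\label{sec:curve}

Let $K:=\Q(\lambda,q)$ and $\cA:=QH\otimes_{\Q[\lambda,q]}K$. This is a finite-dimensional commutative $K$-algebra, hence a product of local algebras. Its factors correspond to the irreducible components of the \emph{spectral curve} $\operatorname{Proj}QH$. We will compute one trace and one determinant on a single factor.

\subsection{Traces on a factor}

Fix a non-zero idempotent $\varepsilon\in\cA$.

\begin{lem}\label{lem:charpoly}
Let $x\in QH[q^{-1}]$ be homogeneous of degree $j$, and let
\[
X^p+a_1X^{p-1}+\dots+a_p
\]
be the characteristic polynomial of multiplication by $x$ on $\varepsilon\cA$. Then $a_i$ is a homogeneous element of $\Q[\lambda,q^{\pm1}]$ of degree $ij$. If $x\in QH$, then $a_i\in\Q[\lambda,q]$.
\end{lem}

\begin{proof}
Let $R$ be $\Q[\lambda,q]$ if $x\in QH$, and $\Q[\lambda,q^{\pm1}]$ otherwise. The characteristic polynomial of $x$ on $\cA$ lies in $R[X]$, and it is homogeneous if we set $\deg X=j$. It is the product of the characteristic polynomials on $\varepsilon\cA$ and $(1-\varepsilon)\cA$. Both lie in $R[X]$ by Gauss's lemma. Both are homogeneous, as factors of a non-zero homogeneous element in a $\Z$-graded domain.
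\end{proof}

\begin{prop}\label{prop:trace}
The trace of multiplication by $\kappa$ on $\varepsilon\cA$ is a rational multiple of $q$.
\end{prop}

\begin{proof}
Let $\Pi$ be the matrix of multiplication by $\varepsilon$. The matrices $\Pi$, $A$ and $S_0$ commute. Multiply \eqref{eq:first_order} by $\Pi S_0^{-1}$ and take the trace. The commutator contributes zero, so
\begin{equation}\label{eq:traces}
\tr\bigl(\Pi S_0^{-1}\,q\partial_qS_0\bigr)=\tr\bigl(\Pi\,\partial_\lambda A\bigr).
\end{equation}
Let $\delta$ be a derivation of $K$. Differentiating $\Pi^2=\Pi$ shows that $\delta\Pi$ maps the image of $\Pi$ into its kernel, and the kernel into the image. Hence $\tr(B\,\delta\Pi)=0$ for every matrix $B$ commuting with $\Pi$. It follows that the right side of \eqref{eq:traces} equals $\partial_\lambda\tr(\Pi A)$. Likewise, for $U:=\Pi S_0+1-\Pi$, the left side equals
\[
\tr\bigl(U^{-1}q\partial_qU\bigr)=\frac{q\partial_q\det U}{\det U}.
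\]
Now $\det U$ is the determinant of $s$ on $\varepsilon\cA$. By Lemma~\ref{lem:charpoly}, applied to $s$ and $s^{-1}$, it is a unit of $\Q[\lambda,q^{\pm1}]$ of degree zero. Such a unit is constant. Therefore $\partial_\lambda\tr(\Pi A)=0$. Finally, $\tr(\Pi A)$ is a linear form in $\lambda$ and $q$, again by Lemma~\ref{lem:charpoly}.
\end{proof}

\subsection{Averaging over the branches}

\begin{thm}\label{thm:average}
Let $F_0$ be a fixed component of real codimension $2c$. There are $k\ge1$ and fixed components $F_1,\dots,F_k$, not necessarily distinct, with
\[
\sum_{i=1}^kH(F_i)=0\qquad\text{and}\qquad\sum_{i=1}^k\dist(F_0,F_i)\le ck.
\]
\end{thm}

\begin{proof}
The class $[F_0]$ restricts to a non-zero multiple of $\lambda^c$ at a point of $F_0$. So it is not nilpotent for the cup product, and hence not nilpotent in $\cA$. Choose a local factor $\varepsilon\cA$ in which it is invertible.

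Let $\Omega$ be the field of Puiseux series in $q$ over an algebraic closure of $\Q(\lambda)$, and let $\ord$ be the order in $q$. The field $\Omega$ is algebraically closed and contains $K$. Let $\varphi_1,\dots,\varphi_k\colon\cA\to\Omega$ be the $K$-algebra homomorphisms that factor through $\varepsilon\cA$. They correspond to the embeddings of its residue field. If $\ell$ is the length of $\varepsilon\cA$, then an element $x$ acts on $\varepsilon\cA$ with characteristic polynomial
\begin{equation}\label{eq:roots}
\prod_{i=1}^k\bigl(X-\varphi_i(x)\bigr)^\ell.
\end{equation}

Elements of $QH[\lambda^{-1}]$ are integral over $\Q[\lambda^{\pm1},q]$, so their images under $\varphi_i$ have non-negative order. The constant term of $\varphi_i$ is then a $\Q[\lambda^{\pm1}]$-algebra homomorphism from the ring \eqref{eq:loc} to a field. Such a homomorphism is the restriction to a point of some fixed component. We call this component $F_i$.

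By \eqref{eq:roots}, the trace of $\kappa$ on $\varepsilon\cA$ is $\ell\sum_i\varphi_i(\kappa)$. By \eqref{eq:kappa}, its constant term is $-\ell\lambda\sum_iH(F_i)$. Proposition~\ref{prop:trace} says that this term vanishes, which is the first assertion.

Next, $\varphi_i(1_{F_i})$ has constant term $1$. Hence Proposition~\ref{prop:vanishing} gives
\[
\ord\varphi_i([F_0])=\ord\varphi_i\bigl([F_0]*1_{F_i}\bigr)\ge\dist(F_0,F_i).
\]
On the other hand, $\prod_i\varphi_i([F_0])^\ell$ is the determinant of $[F_0]$ on $\varepsilon\cA$. It is non-zero by the choice of $\varepsilon$. By Lemma~\ref{lem:charpoly}, it is a homogeneous \emph{polynomial} in $\lambda$ and $q$ of degree $ck\ell$, so its order is at most $ck\ell$. Thus $\sum_i\ord\varphi_i([F_0])\le ck$, and the second assertion follows.
\end{proof}

\begin{example}
Let the circle act linearly on $\CP^n$ with distinct weights $a_0,\dots,a_n$ and fixed points $p_0,\dots,p_n$. Then
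\[
QH=\Q[\lambda,q,x]\Big/\Bigl(\prod_{i=0}^n(x-a_i\lambda)-q^{n+1}\Bigr),
\]
and $\cA$ is a field, with one branch for each fixed point. Up to sign, $[p_0]=q^{n+1}/(x-a_0\lambda)$. It has order $0$ on the branch of $p_0$, and order $n+1$ on each of the other $n$ branches. The average order is exactly $n$.
\end{example}

\section{Applications and examples}\label{sec:applications}

From now on $M$ is a monotone $T$-space.

\subsection{Asymmetry of the moment polytope}\label{sec:asymmetry}

\begin{thm}\label{thm:asymmetry}
Let $H=\langle\mu,\xi\rangle$ with $\xi\in\Lambda^*\setminus\{0\}$, and let $2c$ be the real codimension of the maximum of $H$. Then
\[
\max H\le(-\min H)\sum_{j=1}^c(n-1)^j.
\]
Consequently $-\Delta\subset C_n\Delta$.
\end{thm}

\begin{proof}
Apply Theorem~\ref{thm:average} to the maximum $F_0$. The numbers $y(F_i)$ have average $1$. So there is an index $i$ such that $d:=\dist(F_0,F_i)$ satisfies
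\[
d+y(F_i)\le c+1.
\]
In particular $d\le c+1$. Since $g(t)\ge t+1$ for $t\ge0$, we have $y(F_i)\le c+1-d\le g^{c+1-d}(0)$. By Proposition~\ref{prop:growth},
\[
1+\frac{\max H}{b}=y(F_0)\le g^d\bigl(y(F_i)\bigr)\le g^{c+1}(0)=\sum_{j=0}^c(n-1)^j.
\]
This is the first claim. As $c\le n$, the support function of $\Delta$ is at most that of $-C_n\Delta$ on $\Lambda^*$. By homogeneity and continuity the same holds on $\mathfrak t$, which proves the second claim.
\end{proof}

For $\xi\in\mathfrak t$, let $\wid(\xi)$ be the length of the interval $\langle\Delta,\xi\rangle$. The binomial theorem gives $1+C_n\le n^n$, so
\begin{equation}\label{eq:width}
\wid(\xi)\le n^n\bigl(-\min\langle\Delta,\xi\rangle\bigr).
\end{equation}

\begin{cor}\label{cor:weights}
Let $T=S^1$, and let $b$ be the sum of the weights at the minimum. Then every weight at every fixed point has absolute value at most $n^nb$. In particular, if the action is semifree near its minimum, then all finite stabilizers have order at most $n^{n+1}$.
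\end{cor}

\begin{proof}
Combine \eqref{eq:width} with Remark~\ref{rem:weight_in_polytope}. The order of a finite stabilizer divides some non-zero weight, and $b\le n$ in the semifree case.
\end{proof}

\subsection{Moment polytopes in a box}\label{sec:box}

\begin{defn}
The \emph{box size} of $M$ is
\[
D:=\min\Bigl\{\max_i\wid(\xi_i):\xi_1,\dots,\xi_r\text{ a basis of }\Lambda^*\Bigr\}.
\]
We let $m$ be the largest order of a finite stabilizer of a point of $M$. For a fixed component $F$, we let $m_F$ be the largest absolute value of the determinant of $r$ weights at $F$, computed in a basis of $\Lambda$.
\end{defn}

By the local normal form, $m_F$ is the largest order of a finite stabilizer near $F$. In particular $1\le m_F\le m$.

\begin{thm}\label{thm:box}
Let $F$ be a fixed component such that $\mu(F)$ is a vertex of $\Delta$. Then
\[
r^{-1/2}m^{1/r}\le D\le r\,n^{n+1}m_F.
\]
\end{thm}

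\begin{proof}
Let $\alpha_1,\dots,\alpha_n$ be the weights at $F$. They span $\mathfrak t^*$, because the action is effective. The cone they generate contains no line, by Remark~\ref{rem:weight_in_polytope} and because $\mu(F)$ is a vertex. So this cone has $r$ facets with linearly independent normals.

Each facet contains $r-1$ linearly independent weights. Taking the determinant with these weights, with a suitable sign, defines an inward normal in $\Lambda^*$. We obtain linearly independent $\xi_1,\dots,\xi_r\in\Lambda^*$ with
\[
0\le\langle\alpha_j,\xi_i\rangle\le m_F\qquad\text{for all }i,j.
\]
The function $\langle\mu,\xi_i\rangle$ has a local minimum, hence its global minimum, on $F$. By \eqref{eq:normal}, the minimal value is at least $-n\,m_F$. So \eqref{eq:width} gives $\wid(\xi_i)\le n^{n+1}m_F$.

By the Hermite normal form, $\Lambda^*$ has a basis whose elements are linear combinations of $\xi_1,\dots,\xi_r$ with coefficients in $[0,1]$. The width is a norm on $\mathfrak t$, so each of these elements has width at most $r\,n^{n+1}m_F$. This proves the upper bound.

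For the lower bound, use coordinates in which $D$ is attained. By Remark~\ref{rem:weight_in_polytope}, every weight at every fixed point lies in $[-D,D]^r$. Let $\Gamma$ be the stabilizer of a point $x$, and suppose that it is finite. Let $Y$ be the component of $M^\Gamma$ containing $x$. Then $\Gamma$ is the kernel of the action on $Y$, and $Y$ contains a fixed point. So $\Gamma$ is the common kernel of the weights of $Y$ at that point. Its order is at most the absolute value of the determinant of any $r$ independent ones among them. Hadamard's inequality gives $|\Gamma|\le r^{r/2}D^r$.
\end{proof}

\begin{cor}\label{cor:finite}
Fix $n$ and $m_0$. Consider all monotone $T$-spaces of dimension $2n$ with $m_F\le m_0$ for some fixed component $F$ over a vertex of $\Delta$. Up to automorphisms of $T$, only finitely many moment polytopes, and only finitely many sets of isotropy representations at fixed points, occur among them.
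\end{cor}

\begin{proof}
We have $r\le n$ and $0\in\Delta$. In suitable coordinates, the vertices of $\Delta$ and all weights are therefore lattice points of $[-D,D]^r$, with $D\le n^{n+2}m_0$.
\end{proof}

\begin{rem}
The manifolds in Corollary~\ref{cor:finite} need not form a bounded family. Products of $\CP^1$ with the examples of \cite{FP10} carry semifree circle actions and have unbounded volume.
\end{rem}

\subsection{Isolated fixed points}\label{sec:chern}

In this subsection the fixed points are isolated, so their number is the Euler characteristic $\chi(M)$. Put $B:=(r\,n^{n+1}m+1)^r$. In coordinates where $D$ is attained, let
\[
\xi:=\bigl(1,\,D+1,\,\dots,\,(D+1)^{r-1}\bigr).
\]
Every weight $\alpha$ is a non-zero lattice point of $[-D,D]^r$. Hence, by Theorem~\ref{thm:box},
\begin{equation}\label{eq:generic}
1\le|\langle\alpha,\xi\rangle|\le B\qquad\text{and}\qquad\wid(\xi)\le B.
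\end{equation}

\begin{prop}\label{prop:chern}
Every Chern number of $M$ has absolute value at most $(nB)^n\chi(M)$.
\end{prop}

\begin{proof}
Apply the localization formula to the circle generated by $\xi$. By \eqref{eq:generic}, the $j$-th elementary symmetric function of the weights at a fixed point has absolute value at most $(nB)^j$. The product of the weights has absolute value at least $1$. So each fixed point contributes at most $(nB)^n$.
\end{proof}

\begin{thm}\label{thm:connected}
In each dimension, the monotone $T$-spaces with isolated fixed points and connected stabilizers lie in finitely many complex cobordism classes.
\end{thm}

\begin{proof}
Here $m=1$. Chern numbers determine the cobordism class, so by Proposition~\ref{prop:chern} it suffices to bound $\chi(M)$.

The kernel of a weight $\alpha$ at a fixed point $p$ is a stabilizer, so $\alpha$ is primitive. Let $Y$ be the component of $M^{\ker\alpha}$ through $p$. The circle $T/\ker\alpha$ acts semifreely on $Y$ with isolated fixed points. By \cite{TW00}, it has exactly $2^{\dim Y/2}$ fixed points. The distinct submanifolds $Y$ through a given fixed point have dimensions adding up to $2n$. Together they contain at most $2^n$ fixed points.

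Let $H=\langle\mu,\xi\rangle$, and let $N_j$ be the number of fixed points with $H\le\min H+j$. Then $N_0=1$. Any fixed point other than the minimum has a weight $\alpha$ with $\langle\alpha,\xi\rangle<0$. The corresponding $Y$ contains a fixed point at which the integer $H$ is smaller. Thus $N_{j+1}\le2^nN_j$, and \eqref{eq:generic} gives $\chi(M)\le2^{nB}$.
\end{proof}

\subsection{The size of the constant}\label{sec:examples}

\begin{example}
The semifree circle action on $\CP^2$ whose minimum is a line has $\Delta=[-1,2]$. So the constant $C_2=2$ is optimal. The linear action with weights $(1,a)$ at the minimum, where $a\ge2$, has $\Delta=[-a-1,\,2a-1]$. Here $m=a$ and $D=3a$, so the upper bound of Theorem~\ref{thm:box} has the right order of growth in $m$.
\end{example}

\begin{example}
Let $n=3l$. Consider the polytope in $\R^n$, with coordinates $x_{i,j}$ for $1\le i\le l$ and $1\le j\le3$, defined by
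\[
x_{i,j}\ge0,\qquad\sum_jx_{1,j}\le4,\qquad\sum_jx_{i,j}\le1+3x_{i-1,1}\quad(2\le i\le l).
\]
It is the Delzant polytope of a tower of $\CP^3$-bundles. The point $(1,\dots,1)$ has lattice distance one from every facet. So the tower is monotone, and $H=x_{l,1}-1$ is a normalized Hamiltonian. The maximum of $x_{i,1}$ is $1+3+\dots+3^i$. Hence $\min H=-1$ and $\max H\ge3^{n/3}$.
\end{example}

\begin{question}
Can the constant $C_n$ in Theorem~\ref{thm:asymmetry} be replaced by $C^n$ for an absolute constant $C$?
\end{question}

\end{document}
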